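# The parabolic Harnack inequality implies the logarithmic Sobolev inequality for heat kernel measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two-sided Gaussian or sub-Gaussian heat kernel bounds imply that every heat kernel measure $p_t(x,\cdot)\mu$ satisfies the logarithmic Sobolev inequality with constant $Ct$. No curvature or gradient estimate is assumed. The theorem applies to divergence form operators with measurable coefficients, to all complete manifolds with volume doubling and the Poincaré inequality, and to Sierpiński gaskets and carpets. Conversely, given doubling and the upper bound, the logarithmic Sobolev inequality implies the lower bound. We also obtain a two-sided differential Harnack inequality, Gaussian isoperimetry and an analogue of Nelson's theorem. The result fails for time-dependent coefficients.

## 1. Introduction

### Previous results

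Lust-Piquard [LP] studied Ornstein–Uhlenbeck semigroups on stratified groups whose invariant measure is a heat kernel measure. Their hypercontractivity is equivalent to Gross's logarithmic Sobolev inequality [Gro] for that measure. This raises the general question of which heat kernels satisfy Gross's inequality.

Under nonnegative Ricci curvature the inequality follows from the Bakry–Émery estimate $|\nabla P_tf|\le P_t|\nabla f|$; see [BGL]. The weaker estimate
$$|\nabla P_tf|\le C\,P_t|\nabla f| \tag{1}$$
suffices. H.-Q. Li [Li] proved (1) on the Heisenberg group. Other proofs, and results on further step-two groups, are in [BBBC, El, HL, HZ, MZ].

The strongest result I know is due to Baudoin and Yang [BY]. On a Dirichlet space with a carré du champ, they assume volume doubling and $\|\nabla P_tf\|_\infty\le Ct^{-1/2}\|f\|_\infty$. They deduce a Li–Yau inequality, estimate (1), and logarithmic Sobolev and Bobkov-type inequalities for heat kernel measures. This covers all stratified groups.

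Their work also identifies the limit of this method. Under doubling, (1) is equivalent to the Poincaré inequality together with the Cheng–Yau gradient estimate for harmonic functions [BY, Theorem C]. So (1) fails as soon as harmonic functions are not Lipschitz. This already happens in the plane: for $0<\alpha<1$, the function $r^\alpha\cos\theta$ solves a uniformly elliptic equation in divergence form. On the standard fractals there is not even a carré du champ.

We show that no gradient hypothesis is needed.

### Setting

Let $(X,d)$ be a geodesic metric space with compact closed balls and more than one point. Let $\mu$ be a Radon measure of full support, and put $V(x,r)=\mu(B(x,r))$.

Let $(\mathcal E,\mathcal F)$ be a strongly local, regular, symmetric Dirichlet form on $L^2(\mu)$. Write $\Delta$ for its generator and $\Gamma(f)$ for the energy measure, so that $\mathcal E(f,f)=\Gamma(f)(X)$. In the smooth case $d\Gamma(f)=|\nabla f|^2d\mu$. We assume that $P_t=e^{t\Delta}$ is conservative and has a jointly continuous heat kernel $p_t(x,y)$. Put
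$$\nu_{t,x}=p_t(x,\cdot)\,\mu .$$

Let $\Psi$ be an increasing homeomorphism of $[0,\infty)$ such that, for some $1<\beta_1\le\beta_2$,
$$C_\Psi^{-1}(R/r)^{\beta_1}\le \Psi(R)/\Psi(r)\le C_\Psi(R/r)^{\beta_2},\qquad 0<r\le R. \tag{2}$$
Define
$$r_t=\Psi^{-1}(t),\qquad \Phi(r,t)=\sup_{s>0}\Big(\frac rs-\frac t{\Psi(s)}\Big),\qquad N_t(x,y)=1+\Phi(d(x,y),t).$$
The Gaussian case is $\Psi(r)=r^2$, where $\Phi=r^2/4t$. For $\Psi(r)=r^\beta$ one has $\Phi=c_\beta(r^\beta/t)^{1/(\beta-1)}$.

We consider the following conditions, for all $x,y\in X$ and $r,t>0$:
$$V(x,2r)\le A\,V(x,r), \tag{VD}$$
$$p_t(x,y)\le \frac{A}{V(x,r_t)}\,e^{-\Phi(d(x,y),t)/A}, \tag{UE}$$
$$p_t(x,y)\ge \frac{1}{A\,V(x,r_t)}\,e^{-A\,\Phi(d(x,y),t)}. \tag{LE}$$
Under (VD), the two bounds together are equivalent to the parabolic Harnack inequality with scaling $\Psi$ [Gri, SC, St, BGK].

### Results

Write $\operatorname{Ent}_\nu(g)=\int g\log g\,d\nu-\int g\,d\nu\,\log\int g\,d\nu$.

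**Theorem 1.** *Assume (VD) and (UE). The following are equivalent, with quantitative dependence of the constants.*

(a) *The lower bound (LE) holds, for some constant $A$.*

(b) *There is $C$ such that, for all $t>0$, $x\in X$ and $f\in\mathcal F_{\rm loc}\cap L^2(\nu_{t,x})$,*
$$\operatorname{Ent}_{\nu_{t,x}}(f^2)\le Ct\int p_t(x,\cdot)\,d\Gamma(f). \tag{LSI}$$

(c) *There is $C$ such that $\operatorname{Var}_{\nu_{t,x}}(f)\le Ct\int p_t(x,\cdot)\,d\Gamma(f)$ for all $t,x$ and all bounded $f\in\mathcal F$.*

The key step is a differential Harnack inequality. For $\Psi(r)=r^2$, the lower bound below was obtained in [BY] under their gradient hypothesis.

**Theorem 2.** *Assume (VD), (UE) and (LE). Then, for all $t,x,y$,*
$$c\,N_t(x,y)-C\le t\,\partial_t\log p_t(x,y)\le C\,N_t(x,y). \tag{3}$$
*In particular $t\mapsto t^CP_tf(x)$ is nondecreasing for every $f\ge0$. Moreover,*
$$p_t(x,y')\le C\,p_t(x,y)\quad\text{whenever}\quad \Psi(d(y,y'))\le \frac{t}{3N_t(x,y)}. \tag{4}$$

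For a Borel set $S$, let $S_\varepsilon$ be its open $\varepsilon$-neighbourhood and let $\nu^+(S)=\liminf_{\varepsilon\to0}\nu(S_\varepsilon\setminus S)/\varepsilon$. Write $\langle f\rangle_B$ for the $\mu$-average of $f$ on $B$, and $\operatorname{lip}f(x)=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$.

**Theorem 3.** *Assume (VD), (UE) and (LE) with $\Psi(r)=r^2$. Assume also that, for some $\lambda\ge1$,*
$$\int_B|f-\langle f\rangle_B|\,d\mu\le Cr\int_{\lambda B}\operatorname{lip}f\,d\mu$$
*for all Lipschitz $f$ and all balls $B$ of radius $r$. Then every Borel set $S$ satisfies*
$$\nu_{t,x}^+(S)\ge \frac c{\sqrt t}\;v\sqrt{\log(e/v)},\qquad v=\min\{\nu_{t,x}(S),1-\nu_{t,x}(S)\}.$$

**Corollary 4.** *Assume (VD), (UE) and (LE). There is $c>0$ such that*
$$\|P_{t-s}f\|_{L^{k}(\nu_{s,x})}\le\|f\|_{L^q(\nu_{t,x})}$$
*whenever $0<s<t$, $1<q\le k<\infty$ and $k-1\le(q-1)(t/s)^c$.*

On a stratified group, composing with a dilation turns Corollary 4 into hypercontractivity of the Mehler semigroup of [LP]. That special case also follows from [BY].

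To my knowledge, (LSI), Theorem 2 and Corollary 4 are new for each of the following classes.

* Operators $\operatorname{div}(a(x)\nabla)$ on $\mathbb R^n$, $n\ge2$, with $a$ symmetric, measurable and $\Lambda^{-1}\le a\le\Lambda$. The hypotheses are Aronson's bounds [Ar]. Theorem 3 also applies, and all constants depend only on $n$ and $\Lambda$.
* Complete manifolds with volume doubling and the Poincaré inequality [Gri, SC]. These include every Riemannian metric uniformly equivalent to a complete metric of nonnegative Ricci curvature.
* Neumann heat kernels of inner uniform domains [GS].
* Brownian motion on Sierpiński gaskets and carpets [BP, BB], with their geodesic metrics.

The estimates of Nash, Moser and Aronson hold equally for time-dependent coefficients. Theorem 1 does not, so it is not a formal consequence of those estimates.

**Proposition 5.** *For every $M$ there is a smooth function $a(t,x)$ on $[0,\infty)\times\mathbb R$, with $1/12\le a\le12$, having the following property. The fundamental solution of $\partial_tp=\partial_x(a\,\partial_xp)$ with pole $(0,0)$ has logarithmic Sobolev constant at least $M$ at time $1$.*

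### Method

The bounds (UE) and (LE) determine $p_t(x,y)$ only up to a factor $e^{CN_t(x,y)}$. We cut the bridge from $x$ to $y$ into about $N_t(x,y)$ steps, so that on a typical step they lose only a constant. We then change the durations of individual steps. By time homogeneity, each change computes a ratio $p_{t'}(x,y)/p_t(x,y)$ exactly. This gives Theorem 2.

From Theorem 2 we derive a weighted Poincaré inequality, and from that (LSI). The use of such a weighted inequality follows [BBBC, HZ, BY]. Bridge measures and the time derivative of $\log p_t$ also appear in [BY]. The converse uses the logarithm of the heat kernel, as in Nash [Na].

## 2. Preliminaries

Constants $c,C>0$ depend only on the constants in the hypotheses, and on any subscripts. The notation $\asymp$ has the same dependence. Fix $D\ge1$ with $V(x,R)\le C(R/r)^DV(x,r)$ for $r\le R$.

Besides the usual calculus of energy measures, we use two known results. First, (VD), (UE) and (LE) imply that there is $\lambda\ge1$ with
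$$\int_B|f-\langle f\rangle_B|^2d\mu\le C\,\Psi(r)\,\Gamma(f)(\lambda B) \tag{PI}$$
for all balls $B$ of radius $r$ and all $f\in\mathcal F_{\rm loc}$. See [GHL, Theorem 1.2] and [KM, Theorem 3.2]. Second, Rothaus's lemma [BGL, Lemma 5.1.4] states that for a probability measure $\nu$ and $b\in\mathbb R$,
$$\operatorname{Ent}_\nu((g+b)^2)\le \operatorname{Ent}_\nu(g^2)+2\int g^2d\nu. \tag{5}$$

**Scaling.** Replacing $d$, $\mathcal E$, $\Psi(r)$ by $d/r_t$, $t\mathcal E$, $\Psi(r_tr)/t$ preserves all hypotheses and their constants. So a statement at time $t$ can be reduced to the case $t=1=\Psi(1)$.

**Properties of $\Phi$.** The function $\Phi$ is nonnegative, nondecreasing in $r$ and nonincreasing in $t$. As a supremum of linear functions, it is positively homogeneous and subadditive in $(r,t)$.

Substituting $bs$ for $s$ in its definition and using (2) gives, for $b\ge1$,
$$\Phi(r,kt)\le \Phi(r,t)/b\ \text{ if } k\ge C_\Psi b^{\beta_2-1},\qquad \Phi(r,kt)\ge \Phi(r,t)/b\ \text{ if } k\le C_\Psi^{-1}b^{\beta_1-1}. \tag{6}$$
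Hence multiplying $r$ or $t$ by a fixed constant changes $\Phi$ by at most a constant factor. Also $\Phi(r_t,t)\le C$ by (2), and $\Phi(r,t)\ge r/r_t-1$. Therefore
$$N_t(x,y)\ge d(x,y)/r_t,\qquad N_t(x,y')\asymp N_t(x,y)\ \text{ if } d(y,y')\le r_t. \tag{7}$$

From here to the end of Section 4 we assume (VD), (UE) and (LE).

**Lemma 6.** *There are $\kappa>0$ and an integer $K\ge2$ such that, for all $\tau>0$ and all $x,y,y'$ with $d(y,y')\le r_\tau$,*
$$p_\tau(x,y')+\tau|\partial_\tau p_\tau(x,y)|+\tau^2|\partial_\tau^2p_\tau(x,y)|\le Ce^{-\kappa N_\tau(x,y)}\,p_{K\tau}(x,y), \tag{8}$$
$$p_{\tau/K}(x,y)\ge e^{-CN_\tau(x,y)}\,p_\tau(x,y). \tag{9}$$

*Proof.* Write $N=N_\tau(x,y)$ and $V=V(x,r_\tau)$, and let $g(s)=p_{s\tau}(x,y)$ on $[1,2]$. By (UE) and (6), $\|g\|_\infty\le CV^{-1}e^{-cN}$. We also have
$$g(s)=\big(P_{(s-1/2)\tau}\,p_{\tau/4}(x,\cdot),\ p_{\tau/4}(y,\cdot)\big)_{L^2(\mu)}.$$
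The spectral theorem, (UE), (VD) and (7) give
$$\|g'''\|_\infty\le C\big(p_{\tau/2}(x,x)\,p_{\tau/2}(y,y)\big)^{1/2}\le CV^{-1}N^{D/2}.$$
Apply the interpolation inequality
$$\|g^{(j)}\|_\infty\le C\big(\|g\|_\infty+\|g\|_\infty^{1-j/3}\|g'''\|_\infty^{j/3}\big),\qquad j=1,2,$$
and bound $p_\tau(x,y')$ by (UE) and (7). The left side of (8) is then at most $CV^{-1}e^{-2\kappa N}$ for some $\kappa>0$.

By (6), choose $K$ so that $A\Phi(r,K\tau)\le\kappa\Phi(r,\tau)$ for all $r,\tau$. Then (LE) and (VD) give $p_{K\tau}(x,y)\ge cV^{-1}e^{-\kappa N}$, which proves (8). Finally, $p_{\tau/K}(x,y)\ge cV^{-1}e^{-CN}$ and $p_\tau(x,y)\le AV^{-1}$. Since $N\ge1$, this proves (9). ∎

## 3. Proof of Theorem 2

Fix $x,y$, a step length $\tau>0$ and an integer $m\ge1$. The *bridge* is the random sequence $Z_0=x,Z_1,\dots,Z_m=y$ whose intermediate points have density
$$p_{m\tau}(x,y)^{-1}\prod_{i=1}^mp_\tau(z_{i-1},z_i)$$
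with respect to $\mu^{\otimes(m-1)}$. Put $\xi_i=N_\tau(Z_{i-1},Z_i)$. For any $s_1,\dots,s_m>0$, the semigroup property gives
$$\mathbb E\prod_{i=1}^m\frac{p_{s_i}(Z_{i-1},Z_i)}{p_\tau(Z_{i-1},Z_i)}=\frac{p_{s_1+\dots+s_m}(x,y)}{p_{m\tau}(x,y)}. \tag{10}$$
Take $s_i=K\tau$ for one index $i$, and $s_j=\tau$ for the others. By (8) with $y'=y$,
$$\mathbb E\,e^{\kappa\xi_i}\le C\,\frac{p_{(m+K-1)\tau}(x,y)}{p_{m\tau}(x,y)},\qquad 1\le i\le m. \tag{11}$$

**Lemma 7.** *Let $t=n\tau$ with $n\ge1$ an integer, and let $N=N_t(x,y)$. Then*
$$c\,e^{\kappa N/n}\le\frac{p_{t+(K-1)\tau}(x,y)}{p_t(x,y)}\le C\,e^{CN/n}.$$

*Proof.* For the lower bound take $m=n$. The triangle inequality and the subadditivity of $\Phi$ give $\sum_i\xi_i\ge N$. So $\mathbb E\xi_i\ge N/n$ for some $i$. Now apply (11) and Jensen's inequality.

For the upper bound take $m=n+K-1$ and $T=m\tau=t+(K-1)\tau$. First lengthen every step to $K\tau$. By (8), (10) and Jensen's inequality, followed by (UE) and (LE),
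$$c^m\exp\Big(\kappa\sum_i\mathbb E\xi_i\Big)\le\frac{p_{KT}(x,y)}{p_T(x,y)}\le A^2e^{AN}.$$
Thus $\sum_i\mathbb E\xi_i\le C(m+N)$. Let $I$ be a set of $K$ indices with the smallest values of $\mathbb E\xi_i$. Then $\sum_{i\in I}\mathbb E\xi_i\le C(1+N/n)$.

Now shorten the steps in $I$ to $\tau/K$ and leave the others at $\tau$. The total duration becomes $(m-K)\tau+\tau=t$. By (9), (10) and Jensen's inequality,
$$\frac{p_t(x,y)}{p_T(x,y)}\ge\exp\Big(-C\sum_{i\in I}\mathbb E\xi_i\Big)\ge c\,e^{-CN/n}.\qquad∎$$

To prove Theorem 2, write $\ell(t)=\log p_t(x,y)$ and $N=N_t(x,y)$.

**Step 1: upper bounds.** Take $n=\lceil N\rceil+1\le3N$ and $\tau=t/n$. Lemma 7 gives
$$p_{t+(K-1)\tau}(x,y)\le C\,p_t(x,y). \tag{12}$$
Write (8) with $z$ in place of $x$, drop the exponential factor, and integrate against $p_{t-\tau}(x,z)\,d\mu(z)$. Time derivatives pass through this integral because $s\mapsto p_s(\cdot,y)$ is smooth in $L^2$. With (12) we obtain
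$$p_t(x,y')+\tau|\partial_tp_t(x,y)|+\tau^2|\partial_t^2p_t(x,y)|\le C\,p_t(x,y),\qquad d(y,y')\le r_\tau.$$
This proves (4). It also shows that, for all $t,x,y$,
$$t|\ell'(t)|\le CN,\qquad t^2|\ell''(t)|\le CN^2. \tag{13}$$

**Step 2: a better lower bound for $\ell''$.** We claim that
$$t^2\ell''(t)\ge-CN. \tag{14}$$
Use the bridge with $m=n$ and $\tau$ as in Step 1. By (11) and (12), $\mathbb E\xi_i^2\le C$ for every $i$.

For $0<\eta<1/2$, take all $s_i=(1+\eta)\tau$ in (10), and then all $s_i=(1-\eta)\tau$. Jensen's inequality gives
$$\ell((1\pm\eta)t)-\ell(t)\ge\sum_{i=1}^n\mathbb E\log\frac{p_{(1\pm\eta)\tau}(Z_{i-1},Z_i)}{p_\tau(Z_{i-1},Z_i)}.$$
The logarithms are integrable by (13). Add the two inequalities, and apply the second bound in (13) to each pair $(Z_{i-1},Z_i)$ at times in $[\tau/2,3\tau/2]$. This gives
$$\ell((1+\eta)t)+\ell((1-\eta)t)-2\ell(t)\ge-C\eta^2\sum_{i=1}^n\mathbb E\xi_i^2\ge-C\eta^2N.$$
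Dividing by $\eta^2$ and letting $\eta\to0$ proves (14).

**Step 3: the lower bound in (3).** Fix $M\ge1$ with $ce^{\kappa M}\ge e$, where $c$ is the constant in Lemma 7. If $N<M$, the lower bound follows from (13).

If $N\ge M$, put
$$n=\lfloor N/M\rfloor,\qquad \tau=\frac t{n+K-1},\qquad \delta=(K-1)\tau.$$
Then $t-\delta=n\tau\ge t/K$ and $\delta\le2KMt/N$. Since $N_{t-\delta}(x,y)\ge N\ge nM$, Lemma 7 at time $t-\delta$ gives $\ell(t)-\ell(t-\delta)\ge1$.

By (14) and (6), $\ell''\ge-CN/t^2$ on $[t/K,t]$. Taylor's formula therefore gives
$$1\le\delta\,\ell'(t)+C\delta^2N/t^2.$$
Hence
$$t\,\ell'(t)\ge \frac t\delta-\frac{C\delta N}t\ge\frac N{2KM}-C.\qquad∎$$

## 4. The logarithmic Sobolev and isoperimetric inequalities

By scaling, take $t=1=\Psi(1)$. Fix $o\in X$ and write
$$h=p_1(o,\cdot),\qquad \nu=h\mu,\qquad N=N_1(o,\cdot).$$
Both inequalities follow from the next statement.

**Proposition 8.** *Let $q\in\{1,2\}$ and $\lambda\ge1$. Let $f$ be a bounded Borel function and $\gamma$ a Radon measure such that*
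$$\int_B|f-\langle f\rangle_B|^qd\mu\le C_P\,\Psi(r)^{q/2}\,\gamma(\lambda B) \tag{15}$$
*for all balls $B$ of radius $r$. Put $g=f-\langle f\rangle_{B(o,1)}$ and $J=\int h\,d\gamma$. Then*
$$\int|g|^qN^{q/2}d\nu\le CJ. \tag{16}$$
*If $J\le1$, then also*
$$\int|g|^q\log^{q/2}(e+|g|^q)\,d\nu\le C. \tag{17}$$

In this section constants may also depend on $C_P$ and $\lambda$.

### 4.1. The local scale of the heat kernel

Define
$$\rho(y)=\frac1{2\lambda}\Psi^{-1}\Big(\frac1{3N(y)}\Big),\qquad B_y=B(y,\rho(y)).$$
Then $2\lambda\rho\le1$, and $c/N\le\rho\le CN^{-1/\beta_2}$ by (2). We need four facts.

**(F1)** *If $d(y,z)\le1$, then $N(z)\asymp N(y)$ and $C_0^{-1}\rho(y)\le\rho(z)\le C_0\rho(y)$.*

This follows from (7) and (2).

**(F2)** *If $L\ge1$ and $L\rho(y)\le1$, then $C_L^{-1}h(y)\le h\le C_Lh(y)$ on $LB_y$.*

Divide a geodesic from $y$ to a point of $LB_y$ into at most $\lceil C_0L\rceil$ pieces of length at most $\rho(y)/C_0$. By (F1), inequality (4) applies to each piece in both directions.

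**(F3)** *If $N(y)\ge M\ge1$, there is a point $z$ with*
$$d(y,z)\le C_1M^2\rho(y),\qquad h(z)\ge c\,e^{cM}h(y).$$
*The constants do not depend on $M$.*

Put $\sigma=M/N(y)\le1$. Integrating (3) in time gives
$$p_{1+\sigma}(o,y)\ge ce^{cM}h(y),\qquad p_{1+K\sigma}(o,y)\le e^{CM}h(y).$$
If $d(z,y)\ge Rr_\sigma$, then $p_\sigma(z,y)\le Ce^{-\kappa R}p_{K\sigma}(z,y)$ by (7) and (8). Hence
$$p_{1+\sigma}(o,y)=\int h(z)p_\sigma(z,y)\,d\mu(z)\le\sup_{B(y,Rr_\sigma)}h+Ce^{-\kappa R}p_{1+K\sigma}(o,y).$$
Take $R=C'M$, with $C'$ so large that the last term is at most half of the left side. Since $r_\sigma\le CM\rho(y)$ by (2), this proves (F3).

For a measure $\omega$, write $\mathcal A_L\omega(y)=\omega(LB_y)/\mu(LB_y)$.

**(F4)** *With constants independent of $L\ge1$,*
$$\int_{\{L\rho\le1\}}\mathcal A_L\omega\,d\mu\le C\,\omega(X),\qquad \int_X\mathcal A_1\omega\,d\mu\ge c\,\omega(X).$$

Suppose $L\rho(y)\le1$ and $z\in LB_y$. By (F1) and (VD), $y\in C_0LB_z$ and $\mu(LB_y)\ge c\,\mu(C_0LB_z)$. Fubini's theorem gives the first bound. Conversely, if $y\in C_0^{-1}B_z$, then $z\in B_y$ and $\mu(B_y)\le C\mu(C_0^{-1}B_z)$. This gives the second.

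### 4.2. Proof of (16)

Let $\omega=|g|^qN^{q/2}\nu$. This measure is finite by (UE), (VD) and (7), because $g$ is bounded.

Let $M\ge1$, to be fixed below, and put
$$L=C_1M^2+C_0,\qquad\Omega=\{y:N(y)\ge M,\ \lambda L\rho(y)\le1\}.$$
Since $N\ge d(o,\cdot)$ and $\rho\le CN^{-1/\beta_2}$, the complement of $\Omega$ lies in a ball $B(o,R_M)$. The radius $R_M$ depends only on $M$ and the structural constants.

Let $y\in\Omega$, and take $z$ from (F3). The ball $B^*=LB_y$ contains $B_y$ and $B_z$, and each of these has measure at least $cL^{-D}\mu(B^*)$. By (15),
$$\begin{aligned}\langle|g|^q\rangle_{B_y}&\le2\langle|g|^q\rangle_{B_z}+C_M\big\langle|g-\langle g\rangle_{B^*}|^q\big\rangle_{B^*}\\&\le2\langle|g|^q\rangle_{B_z}+C_M\,N(y)^{-q/2}\,\frac{\gamma(\lambda B^*)}{\mu(\lambda B^*)}.\end{aligned}$$
By (F1)–(F3), with constants independent of $M$, we have $N\asymp N(y)$ on $B^*$, $h\asymp h(y)$ on $B_y$, and $h\ge ce^{cM}h(y)$ on $B_z$. Also $h(y)\le C_Mh$ on $\lambda B^*$. Multiplying by $N(y)^{q/2}h(y)$ therefore gives
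$$\mathcal A_1\omega(y)\le Ce^{-cM}L^D\,\mathcal A_L\omega(y)+C_M\,\mathcal A_{\lambda L}(h\gamma)(y),\qquad y\in\Omega.$$

Integrate this over $\Omega$ and use (F4). On $X\setminus\Omega$, apply (F4) to the restriction of $\omega$ to $B^0=B(o,R_M+1)$. The result is
$$\omega(X)\le Ce^{-cM}M^{2D}\,\omega(X)+C_MJ+C\,\omega(B^0).$$
Fix $M$ so that the first coefficient on the right is at most $1/2$, and absorb that term.

The ball $\lambda B^0$ now has a fixed radius. On it, $N\asymp1$ and $h\asymp V(o,1)^{-1}$. Since $\langle g\rangle_{B(o,1)}=0$, (VD) and (15) give
$$\omega(B^0)\le \frac C{V(o,1)}\int_{B^0}|g-\langle g\rangle_{B^0}|^qd\mu\le \frac{C\,\gamma(\lambda B^0)}{V(o,1)}\le CJ.$$
This proves (16).

### 4.3. Proof of (17)

Assume $J\le1$. By (16), the measure $\omega+h\gamma$ has mass at most $C$. Fix $y$ and put
$$B=B_y,\qquad B^+=2\lambda B,\qquad b=\frac1{\mu(B)}\Big(\int_{B^+}|g|^qd\mu+N(y)^{-q/2}\gamma(B^+)\Big).$$
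By (F1), (F2) and (VD),
$$N(y)^{q/2}h(y)\,b\le C\,\mathcal A_{2\lambda}(\omega+h\gamma)(y)\le C/\mu(B). \tag{18}$$
By symmetry of the kernel, (LE) and (VD),
$$h(y)\mu(B)\ge c\rho(y)^De^{-AN(y)}\ge e^{-CN(y)}.$$
Hence
$$\log(e+b)\le CN(y). \tag{19}$$

Suppose $b>0$. We claim that for $u\ge1$,
$$\int_{B\cap\{|g|^q>ub\}}|g|^qd\mu\le Cu^{-q/(2D)}\,b\,\mu(B). \tag{20}$$
For $0<\eta\le1$, cover $B$ by balls $Q_j$ of radius $\eta\rho(y)$ centred on a maximal $\eta\rho(y)$-separated subset of $B$. The balls $\lambda Q_j$ lie in $B^+$ and have bounded overlap. By (VD), $|\langle g\rangle_{Q_j}|^q\le C_2\eta^{-D}b$.

If $u\le2^qC_2$, then (20) is trivial. Otherwise choose $\eta$ so that $2^qC_2\eta^{-D}=u$. On $Q_j\cap\{|g|^q>ub\}$ we then have $|g|\le2|g-\langle g\rangle_{Q_j}|$. By (15) and (2), the left side of (20) is at most
$$C\,\Psi(\eta\rho(y))^{q/2}\gamma(B^+)\le C\eta^{q/2}N(y)^{-q/2}\gamma(B^+)\le C\eta^{q/2}b\,\mu(B).$$
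This proves (20).

Integrating (20) against $du/u$ over $[1,\infty)$ gives $\langle|g|^q\log_+(|g|^q/b)\rangle_B\le Cb$. By (19), and since $q\le2$,
$$\log^{q/2}(e+|g|^q)\le CN(y)^{q/2}+\log_+(|g|^q/b).$$
Combining these bounds with (18),
$$h(y)\,\big\langle|g|^q\log^{q/2}(e+|g|^q)\big\rangle_{B_y}\le C\,\mathcal A_{2\lambda}(\omega+h\gamma)(y).$$
This also holds when $b=0$. Integrating in $y$ and using (F2) and (F4) proves (17). ∎

### 4.4. Proof of (a)⇒(b)⇒(c) in Theorem 1

Let $f\in\mathcal F_{\rm loc}$ be bounded. By (PI), Proposition 8 applies with $q=2$ and $\gamma=\Gamma(f)$. The case $J=\infty$ is trivial. If $J=0$, then $f$ is constant by (16). Otherwise normalize $f$ so that $J=1$.

By (17), $\operatorname{Ent}_\nu(g^2)\le C+1/e$. By (16), $\int g^2d\nu\le C$. So (5) gives $\operatorname{Ent}_\nu(f^2)\le C$, which is (LSI). The unbounded case follows from Fatou's lemma, because truncation does not increase the energy measure.

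For (b)⇒(c), apply (LSI) to $1+\varepsilon f$ and let $\varepsilon\to0$. ∎

### 4.5. Proof of Theorem 3

Take $q=1$, $f=\min\{1,(2-d(\cdot,S)/\varepsilon)_+\}$ and $\gamma=(\operatorname{lip}f)\mu$. Then $J\le\nu(S_{3\varepsilon}\setminus S)/\varepsilon$.

Let $E$ be a Borel set with $\nu(E)=v>0$. If $J>0$, split $E$ at the level $|g|=Jv^{-1/2}$ and apply (17) to $f/J$. This gives
$$\int_E|g|\,d\nu\le J\sqrt v+\frac{CJ}{\sqrt{\log(e+v^{-1/2})}}\le\frac{CJ}{\sqrt{\log(e/v)}}.$$
If $J=0$, the same bound follows from (16).

We have $f=1$ on $S$ and $f=0$ on $X\setminus S_{3\varepsilon}$, so $|g|\ge1/2$ on at least one of these two sets. Thus the increasing continuous function $\mathcal I(v)=v\sqrt{\log(e/v)}$ on $[0,1]$ satisfies
$$\mathcal I\big(\min\{\nu(S),1-\nu(S_{3\varepsilon})\}\big)\le C\,\nu(S_{3\varepsilon}\setminus S)/\varepsilon.$$
We may assume $\nu^+(S)<\infty$. Let $3\varepsilon\to0$ along a sequence realizing $\nu^+(S)$. Then $\nu(S_{3\varepsilon})\to\nu(S)$, and the theorem follows. ∎

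## 5. The converse

We use the following identity. Let $u_s,v_s$ be bounded nonnegative $L^2$ semigroup solutions of $\partial_su=\Delta u$ and $\partial_sv=-\Delta v$. Let $\theta$ be smooth on $[0,\infty)$ with $\theta(0)=0$. The chain and product rules give
$$\frac d{ds}\int\theta(u_s)v_s\,d\mu=-\mathcal E(u_s,\theta'(u_s)v_s)+\mathcal E(\theta(u_s),v_s)=-\int\theta''(u_s)\,v_s\,d\Gamma(u_s). \tag{21}$$

*Proof of (c)⇒(a) in Theorem 1.* Assume (VD), (UE) and (c), and normalize $\Psi(1)=1$. Let $d(x,x')\le1$ and $V=V(x,1)$. We first show that $Vp_3(x,x')\ge c$.

By (UE), (VD) and conservativeness, there is a constant $R$ such that $\nu_{s,z}(B(z,R))\ge3/4$ for all $z$ and all $s\in[1,2]$. The Cauchy–Schwarz inequality then gives
$$p_3(x,x)=\|p_{3/2}(x,\cdot)\|_2^2\ge c/V.$$
Put $u_s=Vp_s(x,\cdot)$ and $w=V^{-1}(1+d(x,\cdot))^{-D-1}$. For $s\in[1,2]$ and $d(x,z)\le1$, the same facts give
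$$u_s\le C,\qquad\int w\,d\mu\le C,\qquad P_sw\ge cw,\qquad p_s(z,\cdot)\le Cw.$$

Suppose that $Vp_3(x,x')\le e^{-H}$ with $H\ge1$. We must bound $H$. Let $g_s=\log(1+e^Hu_s)$, so that $g_s\in\mathcal F$ and $0\le g_s\le CH$. By (21),
$$\frac d{ds}\int g_s\,P_{3-s}w\,d\mu=\int P_{3-s}w\,d\Gamma(g_s)\ge c\int w\,d\Gamma(g_s).$$
So there is $s\in[1,2]$ with $\int w\,d\Gamma(g_s)\le CH$. Fix this $s$, and write $g=g_s$ and $G=P_{3-s}g$. By (c),
$$\operatorname{Var}_{\nu_{3-s,z}}(g)\le CH\qquad\text{whenever } d(x,z)\le1. \tag{22}$$

At $x'$, Jensen's inequality gives
$$G(x')\le\log\big(1+e^HVp_3(x,x')\big)\le\log2.$$
At $x$, we have $\int u_s\,d\nu_{3-s,x}=Vp_3(x,x)\ge c$ and $u_s\le C$. Hence $g\ge H-C$ on a set of $\nu_{3-s,x}$-measure at least $c$. By (22), $G(x)\ge H-C\sqrt H$.

Let $z$ lie on a geodesic from $x$ to $x'$. By (22) and Chebyshev's inequality, for a suitable constant $C_3$ the set
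$$E_z=\{y\in B(x,R+1):|g(y)-G(z)|\le C_3\sqrt H\}$$
has $\nu_{3-s,z}$-measure at least $1/2$. Therefore $\mu(E_z)\ge cV$.

The function $G$ is continuous. If $H$ is large, it takes on the geodesic every value between $\log2$ and $H/2$. So at least $c\sqrt H$ of the sets $E_z$ are pairwise disjoint. They all lie in a ball of measure at most $CV$, and hence $H\le C$.

Undoing the scaling, there is $\delta\in(0,1)$ such that
$$p_t(x,x')\ge c/V(x,r_t)\qquad\text{whenever } d(x,x')\le\delta r_t. \tag{23}$$

We finish with the usual chaining argument. For arbitrary $x,y$, put $n=1+\lceil\Phi(6d(x,y)/\delta,t)\rceil$, so that $n\le CN_t(x,y)$. Taking $s=r_{t/n}$ in the definition of $\Phi$ shows that $d(x,y)/n\le\delta r_{t/n}/3$. Divide a geodesic from $x$ to $y$ into $n$ equal pieces. In the $n$-step semigroup formula, restrict the integration to the balls of radius $\delta r_{t/n}/3$ around the division points. Then (23) and (VD) give $p_t(x,y)\ge c^n/V(x,r_t)$, which is (LE). ∎

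## 6. Proof of Corollary 4

We follow Gross's argument [Gro]. Let $C_*$ be the constant in (LSI), and put
$$k(s)=1+(q-1)(t/s)^{4/C_*}.$$
By positivity and density it suffices to treat $f=\varepsilon+f_1$, with $\varepsilon>0$ and $0\le f_1\in C_c(X)$.

Let $u_s=P_{t-s}f$ and $F(s)=\int u_s^{k(s)}d\nu_{s,x}$. Apply (21), with time reversed, to $u_s-\varepsilon$ and $p_s(x,\cdot)$. Differentiating the exponent as well, we obtain
$$k^2F\,\frac d{ds}\log F^{1/k}=k'\operatorname{Ent}_{\nu_{s,x}}(u_s^k)+4(k-1)\int p_s(x,\cdot)\,d\Gamma(u_s^{k/2}).$$
Since $-k'(s)\,C_*s=4(k(s)-1)$, the right side is nonnegative by (LSI). So $\|u_s\|_{L^{k(s)}(\nu_{s,x})}$ is nondecreasing in $s$. It tends to $\|f\|_{L^q(\nu_{t,x})}$ as $s\to t$. This proves the corollary with $c=4/C_*$, smaller exponents following from Hölder's inequality. ∎

## 7. Proof of Proposition 5

We construct a solution that is too flat near one distant point.

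**A phase function.** Choose a logarithmic cutoff $\chi\in C_c^\infty(\mathbb R^2)$, with $0\le\chi\le1$, $\chi=1$ near the origin and $(|s|+|\xi|)|\nabla\chi(s,\xi)|\le1/8$. Put
$$S^1(s,\xi)=\xi-s-\chi(s,\xi)\,(\xi/2-3s/4).$$
Then $\partial_\xi S^1\in[3/8,9/8]$ and $-\partial_sS^1\in[1/8,9/8]$. So $S=S^1$ satisfies
$$\partial_\xi S>0,\qquad \frac1{11}\le\frac{-\partial_sS}{(\partial_\xi S)^2}\le8. \tag{24}$$

For $k,\eta>0$, the function $\eta S^1(k^2s/\eta,k\xi/\eta)$ also satisfies (24). It equals $(k/2)\xi-(k/2)^2s$ near the origin. It equals $k\xi-k^2s$ outside a neighbourhood of the origin that shrinks with $\eta$.

Nest $j$ such copies, with $k=1,1/2,1/4,\dots$. This gives a smooth $S$ satisfying (24) such that $W=S-(\xi-s)$ has compact support, and $S=k\xi-k^2s$ near the origin with $k=2^{-j}$.

**The coefficient.** Fix $j$ and let $R\to\infty$. The $O$-terms below may depend on $j$. Define
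$$U^0(t,x)=-\log\int_x^\infty\frac{e^{-y^2/4t}}{\sqrt{4\pi t}}\,dy,\qquad U=U^0+R\,W\big(R(t-1),\,x-2R\big),\qquad F=e^{-U}.$$
Let $(s,\xi)=(R(t-1),x-2R)$ range over a fixed rectangle containing $\operatorname{supp}W$ in its interior. There the standard Gaussian tail estimates give
$$U^0_x=R+O(1),\qquad U^0_{xx}=O(1),\qquad -U^0_t=(U^0_x)^2-U^0_{xx}=R^2+O(R).$$
Hence
$$U_x=R\,\partial_\xi S+O(1),\qquad U_t=R^2\partial_sS+O(R),\qquad U_{xx}=O(R).$$

On the rectangle set
$$a=\frac{F_t}{F_{xx}}=\frac{-U_t}{U_x^2-U_{xx}},$$
and set $a=1$ elsewhere. For large $R$, the function $a$ is smooth, and $1/12\le a\le12$ by (24). The function $p=-F_x=U_xe^{-U}$ is positive and solves $\partial_tp=\partial_x(a\,\partial_xp)$. It agrees with the Gaussian kernel outside a compact subset of $\{t>0\}$. So it is the fundamental solution with pole $(0,0)$.

**The test function.** Let $\nu=p(1,x)\,dx$ and $f(x)=\varphi(kR(x-2R))$, where $\varphi\in C_c^\infty(-1,1)$ is fixed and nonzero.

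On the interval $|x-2R|\le1/(kR)$, both $U_x$ and $-\partial_x\log p$ equal $kR+O(1)$ at $t=1$. For large $R$, therefore, $F$ and $p$ vary on this interval by at most an absolute constant factor. Also $F(1,2R)\le e^{-R^2}$. Jensen's inequality now gives
$$\operatorname{Ent}_\nu(f^2)\ge\log\frac1{\nu(\operatorname{supp}f)}\int f^2d\nu\ge\frac{R^2}2\int f^2d\nu,$$
whereas
$$\int f'^2d\nu\le Ck^2R^2\int f^2d\nu$$
with $C$ independent of $j$. The logarithmic Sobolev constant of $\nu$ is thus at least $c\,4^j$, and $j$ is arbitrary. ∎
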